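\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{defn*}{Definition}

\newcommand{\V}{\mathsf V}
\newcommand{\Ht}{\mathsf H^2}
\newcommand{\Teich}{\mathcal T}
\newcommand{\ML}{\mathsf{ML}}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title[Bending laminations]{Anti-de Sitter spacetimes are determined by their bending laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An anti-de Sitter spacetime over a closed surface $\Sigma$ has a convex core, whose two boundary surfaces are bent along measured laminations. Mess asked in 1990 whether these laminations determine the spacetime. We prove that they do, apart from the Fuchsian case, in which both vanish. Equivalently, the composition of the left earthquakes along two laminations which fill $\Sigma$ has only one fixed point in Teichm\"uller space. The proof examines an affine deformation of a Fuchsian group one ideal triangle at a time, in a way that resembles work of Charette, Drumm and Goldman on Margulis spacetimes. It yields a sum-of-squares formula relating the shear coordinates of two transverse ideal triangulations.
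\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An \emph{anti-de Sitter spacetime} over a closed oriented surface $\Sigma$ of genus at least two is a maximal globally hyperbolic Lorentzian $3$-manifold of curvature $-1$ with Cauchy surface $\Sigma$. Such a spacetime has a compact convex core. The upper and lower boundaries of the core are hyperbolic surfaces, bent along measured laminations $\lambda_+$ and $\lambda_-$. Both laminations vanish when the spacetime is Fuchsian, and otherwise they fill $\Sigma$. Our goal is to prove that \emph{a non-Fuchsian spacetime is determined by its two bending laminations} (Theorem~\ref{thm:Bending}). This answers a question of Mess~\cite{Mess}; see also \cite{Notes,Open}.

The question can be posed without Lorentzian geometry. By Thurston's earthquake theorem, two points $X\neq X'$ of Teichm\"uller space determine a left earthquake from $X$ to $X'$ and a left earthquake from $X'$ back to $X$. Mess showed that the laminations of these two earthquakes are twice the bending laminations of the spacetime with left and right holonomies $X$ and $X'$. So we must prove that \emph{the composition of the left earthquakes along two filling laminations has only one fixed point} (Theorem~\ref{thm:FixedPoint}).

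The closest earlier work is that of Bonsante and Schlenker~\cite{BS}. They proved that a fixed point always exists, and that it is unique once both laminations are multiplied by a sufficiently small constant. Danciger, Maloni and Schlenker~\cite{DMS} proved the analogous rigidity for ideal polyhedra, where no group acts. To our knowledge, uniqueness on closed surfaces was otherwise open, even for weighted multicurves. The hyperbolic counterpart, a conjecture of Thurston, was proved for multicurves by Bonahon and Otal~\cite{BO}, for the once-punctured torus by Series~\cite{Series}, and in general by Dular and Schlenker~\cite{DS}. That line of work rests on the rigidity of hyperbolic cone-manifolds~\cite{HK}, whose proof needs a positive definite metric.

Our argument has a parallel in the study of Margulis spacetimes by Charette, Drumm and Goldman~\cite{CDG}. They describe an affine deformation of a Fuchsian group over each triangle of an ideal triangulation. The data over a triangle are normalized at a canonical center and expanded in the null vectors at its three vertices. Each Margulis invariant then becomes a sum of terms whose signs are visible. (See \cite{DGK} for a related approach through the arc complex.) A closed surface has no proper affine deformations~\cite{Mess}, so crooked planes themselves play no part here. Centers and null vectors also appear in our proof, however, for affine deformations which shear along the edges of the triangulation.

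An infinitesimal deformation of a hyperbolic surface can be written as a shear $h$ along one ideal triangulation, and also as a shear $k$ along a second one transverse to it. The main new result is a formula (Theorem~\ref{thm:Squares}) for the intersection number $I(h,k)$. Each triangle of the second triangulation has a center, which is a triangle of the first. Measuring $h$ from these centers turns $I(h,k)$ into a sum of squares. The coefficients are inner products of future-pointing null vectors, so $I(h,k)<0$.

Since $I$ does not depend on the hyperbolic structure, it follows that the derivative of an earthquake along the first triangulation, written in the coordinates of the second, never has eigenvalue $-1$. Length functions are convex in shear coordinates, so this derivative turns every vector in the same sense, and it cannot complete a half turn. Earthquakes are therefore strictly monotone maps with respect to the symplectic form (Theorem~\ref{thm:Monotone}), and uniqueness follows at once. The linear algebra in this step belongs to Krein's theory of positive symplectic paths; see \cite{Ekeland}. Our handling of infinite laminations follows Bonahon~\cite{Bonahon} and S\"ozen--Bonahon~\cite{SB}. We do not treat Mess's companion question about the induced metrics on the boundary of the core.

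Sections \ref{sec:Notation} and \ref{sec:Hyperbolic} fix notation and state the known results which we use. Section~\ref{sec:Affine} describes affine deformations in terms of an ideal triangulation. Section~\ref{sec:Transverse} compares two ideal triangulations and proves the sum-of-squares formula. Section~\ref{sec:Earthquakes} deduces that earthquakes are monotone, and the final Section~\ref{sec:AdS} applies this to spacetimes.

\section{Notation and terminology}\label{sec:Notation}

\subsection{Surfaces and laminations}
Throughout, $\Sigma$ is closed, oriented and of genus at least two. Write $\Gamma$ for its fundamental group, $\Teich$ for its Teichm\"uller space and $\ML$ for its space of measured laminations. For $\lambda\in\ML$, let $\ell_\lambda$ be the length function on $\Teich$, and let $E_\lambda\colon\Teich\to\Teich$ be the left earthquake.

\begin{defn*}
Two measured laminations $\lambda,\mu$ \emph{fill} if
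$i(\lambda,\nu)+i(\mu,\nu)>0$ for every nonzero $\nu\in\ML$.
\end{defn*}

\subsection{Lorentzian vectors}
Let $\V$ be an oriented, time-oriented vector space with an inner product $v\cdot w$ of signature $(2,1)$. The hyperbolic plane $\Ht$ consists of the future-pointing vectors $x$ with $x\cdot x=-1$. Points at infinity are represented by future-pointing null vectors. Two such vectors satisfy
\begin{equation}\label{eq:Null}
\xi\cdot\eta<0\quad\text{unless they are proportional.}
\end{equation}

Each $x\in\Ht$ defines a Euclidean norm $|w|_x^2=w\cdot w+2(w\cdot x)^2$. These norms are permuted by isometries, the norms at two points a bounded distance apart are comparable, and $|v\cdot w|\le|v|_x|w|_x$. If $x_t$ is a unit-speed ray tending to the null vector $\eta$, then
\begin{equation}\label{eq:Decay}
|\eta|_{x_t}=e^{-t}|\eta|_{x_0}.
\end{equation}

A transversely oriented geodesic has a unit-spacelike \emph{normal} $s$, with $s\cdot x>0$ on the side to which it points. We identify $\V$ equivariantly with the Lie algebra of isometries of $\Ht$. The vector $s$ then generates the unit-speed translation along this geodesic, toward the left of an observer facing in the direction $s$. A point $X\in\Teich$ makes $\V$ a $\Gamma$-module, and
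\[
T_X\Teich=H^1(\Gamma,\V).
\]
Thus a tangent vector is a class of affine actions $w\mapsto\gamma w+u(\gamma)$ of $\Gamma$ on $\V$.

\subsection{Ideal triangles}
The three outward normals of an ideal triangle have pairwise inner products $-1$. So the sum of two of them is null and orthogonal to both. It has negative product with the interior points of the triangle, and is therefore future-pointing.

\begin{defn*}
The \emph{vertex vector} at a vertex of an ideal triangle is the sum of the outward normals of the two sides ending there.
\end{defn*}

\noindent
It is a future-pointing null vector representing that vertex.

\section{Hyperbolic geometry}\label{sec:Hyperbolic}

This section collects the background on earthquakes and shear coordinates. None of it is new.

\subsection{Earthquakes}
\begin{thm}[Kerckhoff \cite{K83,K85,K92}, Wolpert \cite{Wolpert}]\label{thm:Kerckhoff}
\leavevmode
\begin{enumerate}
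\item The function $\ell_\lambda$ is real analytic, and $t\mapsto E_{t\lambda}$ is the flow of a real analytic vector field $e_\lambda$.
\item A constant multiple $\omega$ of the Weil--Petersson symplectic form satisfies $\omega(v,e_\lambda)=d\ell_\lambda(v)$ for all $\lambda$ and $v$. In particular earthquakes preserve $\omega$.
\item If $\lambda$ and $\mu$ fill, then $\ell_\lambda+\ell_\mu$ is a proper function on $\Teich$.
\end{enumerate}
\end{thm}

\subsection{Ideal triangulations}
By an \emph{ideal triangulation} of $\Sigma$ we mean a maximal geodesic lamination $\LL$. It may have uncountably many leaves, and every geodesic lamination lies in one. We always lift $\LL$ to the universal cover. Its complement there is a union of open ideal triangles, the \emph{plaques}. The group $\Gamma$ permutes the plaques freely, with finitely many orbits. Whether leaves and plaques cross or separate one another depends only on their endpoints, and not on the hyperbolic structure.

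For plaques $P_0,P_1$, let $[P_0,P_1]$ be the set of leaves separating them. A plaque is \emph{between} $P_0$ and $P_1$ if it separates them.

\begin{defn*}
A \emph{transverse cocycle} is a symmetric, $\Gamma$-invariant, real function $h$ on pairs of plaques, such that $h(P,P)=0$ and
\[
h(P_0,P_1)=h(P_0,P)+h(P,P_1)
\]
whenever $P$ is between $P_0$ and $P_1$.
\end{defn*}

\noindent
Transverse cocycles form a finite-dimensional vector space $\HH(\LL)$. It contains the measured laminations supported in $\LL$.

\subsection{Shear coordinates}
A hyperbolic structure $X$ has a \emph{shearing cocycle} $\sigma_\LL(X)\in\HH(\LL)$, which records how far the plaques are slid to the left of one another.

\begin{thm}\label{thm:Shear}
Let $\LL$ be an ideal triangulation.
\begin{enumerate}
\item The map $\sigma_\LL$ is a real analytic diffeomorphism from $\Teich$ onto an open convex cone in $\HH(\LL)$.
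\item If $\lambda$ is supported in $\LL$, then $\sigma_\LL(E_\lambda X)=\sigma_\LL(X)+\lambda$.
\item In these coordinates $\omega$ has constant coefficients.
\item In these coordinates $\ell_\nu$ is a convex function, for every $\nu\in\ML$.
\end{enumerate}
\end{thm}

\noindent
Parts (1) and (2) are due to Thurston~\cite{Thurston} and Bonahon~\cite{Bonahon}, and part (3) to S\"ozen and Bonahon~\cite{SB}. Part (4) was proved by Bestvina, Bromberg, Fujiwara and Souto~\cite{BBFS} when $\LL$ has finitely many leaves. The general case is due to Th\'eret~\cite{Theret} and to Mazzoli and Viaggi~\cite{MV}.

\section{Affine deformations}\label{sec:Affine}

In this section we fix $X\in\Teich$, an ideal triangulation $\LL$, and a tangent vector $v\in T_X\Teich$. Put $h=d\sigma_\LL(v)$. The corresponding affine deformation attaches a point of $\V$ to each plaque. We recover $h$ from these points, and then introduce their moments.

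\subsection{Summing over plaques}
Let $\kappa$ be a geodesic segment from a point of a plaque $P_0$ to a point of another plaque $P_1$. Choose the normals of the leaves in $[P_0,P_1]$ to point from $P_0$ toward $P_1$. For a plaque $P$ met by $\kappa$, let $s_P^-$ and $s_P^+$ be the normals of the sides through which $\kappa$ enters and leaves $P$.

We use the following estimates from \cite{Bonahon}. The leaves meet $\kappa$ in a set of measure zero, and the normal of a leaf is a Lipschitz function of its intersection with $\kappa$. Each plaque $P$ between $P_0$ and $P_1$ has a \emph{divergence radius} $r(P)$, which we take to be a positive integer. Each value of $r$ occurs at most $C$ times, and
\begin{equation}\label{eq:Radius}
\operatorname{length}(\kappa\cap P)\le Ce^{-c\,r(P)},\qquad
|h(P_0,P)|\le C\,r(P).
\end{equation}
The constants $C,c>0$ depend only on $X$, $\LL$, $\kappa$ and $h$. In particular $s_P^--s_P^+=O(e^{-c\,r(P)})$.

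Let $f$ be a real function on the plaques met by $\kappa$, of at most polynomial growth in $r$. Define
\begin{equation}\label{eq:Integral}
\int_{P_0}^{P_1}s\,df:=f(P_1)\,s_{P_1}^--f(P_0)\,s_{P_0}^+
+\sum_{P}f(P)\,(s_P^--s_P^+),
\end{equation}
where the sum is over the plaques between $P_0$ and $P_1$. If $f$ takes values in $\V$, the same formula with inner products defines the number $\int s\cdot df$. When only finitely many leaves are crossed, \eqref{eq:Integral} is the sum over these leaves of the normal times the jump of $f$.

The series converges absolutely. The integral is additive under subdivision at a plaque. It is unchanged when $P_0$ and $P_1$ are exchanged and all normals are reversed. It vanishes when $f$ is constant, because a Lipschitz function on a compact null subset of $\kappa$ changes only across the gaps.

\subsection{Positions}
\begin{prop}[Bonahon \cite{Bonahon}, S\"ozen--Bonahon \cite{SB}]\label{prop:Position}
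For every cocycle $u\in Z^1(\Gamma,\V)$ representing $v$, there is a map $a$ from the set of plaques to $\V$ such that
\begin{align}
a(\gamma P)&=\gamma\,a(P)+u(\gamma),\label{eq:Equivariant}\\
a(P_1)-a(P_0)&=\int_{P_0}^{P_1}s\,dH,\qquad H=h(P_0,\cdot).\label{eq:Position}
\end{align}
\end{prop}

\noindent
This is the derivative of Bonahon's product formula for a shear. Adding a constant to $a$ changes $u$ by a coboundary, which is why any representative $u$ may be used. We call $a(P)$ the \emph{position} of $P$. By \eqref{eq:Radius} and \eqref{eq:Position}, a plaque $P$ between $P_0$ and $P_1$ satisfies $a(P)-a(P_0)=O(r(P))$. Hence
\begin{equation}\label{eq:LogGrowth}
a(P)-a(P_0)=O\big(1+|\log\operatorname{length}(\kappa\cap P)|\big).
\end{equation}

\begin{lemma}\label{lem:Recover}
$\displaystyle h(P_0,P_1)=\int_{P_0}^{P_1}s\cdot da$.
\end{lemma}

\begin{proof}
Both sides are additive. Subdivide $\kappa$ at the finitely many plaques with $r\le N$, and consider one piece, from $P'$ to $P''$. Put
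\[
\epsilon=\sum_P r(P)e^{-c\,r(P)},
\]
summed over the plaques between $P'$ and $P''$. These plaques have $r(P)>N$, so $h(P',P)$ and $a(P)-a(P')$ are both $O(r(P))$, with constants independent of $N$. Subtracting the constant $a(P')$ from $a$ does not change the integral. Therefore
\[
\int_{P'}^{P''}s\cdot da=\big(a(P'')-a(P')\big)\cdot s_{P''}^-+O(\epsilon).
\]
By \eqref{eq:Position}, $a(P'')-a(P')=h(P',P'')\,s^-_{P''}+O(\epsilon)$. Since $s^-_{P''}$ is a unit vector, the integral equals $h(P',P'')+O(\epsilon)$. The sum of $\epsilon$ over all pieces tends to $0$ as $N\to\infty$.
\end{proof}

\subsection{Moments}
\begin{defn*}
The \emph{moment} of a pair of plaques is the vector
\[
W(P_0,P_1):=H(P_1)\,a(P_1)-H(P_0)\,a(P_0)-\frac12\int_{P_0}^{P_1}s\,d(H^2),
\]
where $H$ is $h(P_0,\cdot)$ plus any constant.
\end{defn*}

\noindent
For finitely many leaves, this is the sum over the leaves of the shear times the average of the positions on the two sides.

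\begin{lemma}\label{lem:Moment}
The moment does not depend on the constant. It is symmetric, it is additive under subdivision, and
\[
W(\gamma P_0,\gamma P_1)=\gamma\,W(P_0,P_1)+h(P_0,P_1)\,u(\gamma).
\]
\end{lemma}

\begin{proof}
Adding $c$ to $H$ adds $c\big(a(P_1)-a(P_0)-\int s\,dH\big)$ to $W$, and this is zero by \eqref{eq:Position}. We may therefore use one function $H$ on all pieces of a subdivision, which gives additivity. Exchanging $P_0$ and $P_1$ replaces $H$ by $-H$ and leaves the integral of $H^2$ unchanged, which gives symmetry. The last assertion follows from \eqref{eq:Equivariant}.
\end{proof}

\section{Transverse ideal triangulations}\label{sec:Transverse}

Two ideal triangulations $\LL$ and $\MM$ are \emph{transverse} if they have no common leaf. We fix such a pair. The letter $P$ will denote plaques of $\LL$, and $Q$ plaques of $\MM$. This section defines an intersection pairing between $\HH(\LL)$ and $\HH(\MM)$, and shows that it is negative on the two descriptions of any nonzero tangent vector.

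\subsection{Boxes}
No leaf of $\LL$ shares an endpoint with a leaf of $\MM$. Indeed, two asymptotic leaves would accumulate in the compact surface on a common leaf. By compactness also, the angles at which $\LL$ crosses $\MM$ are bounded away from $0$ and $\pi$.

Suppose that $[P_0,P_1]$ and $[Q_0,Q_1]$ are nonempty, and that every leaf of the first crosses every leaf of the second. The set of these crossing points is compact and open in $\LL\cap\MM$, and we write it as $[P_0,P_1]\times[Q_0,Q_1]$. In $\Sigma$, the set $\LL\cap\MM$ is compact, and is locally the product of two totally disconnected subsets of an interval. So it can be partitioned into finitely many small product sets of this kind. Fix such a partition once and for all, and call the lifts of its members \emph{boxes}.

The group $\Gamma$ permutes the boxes freely, with finitely many orbits. For a given hyperbolic structure, the boxes have bounded diameter, and distinct boxes are at least some distance $\delta>0$ apart.

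For a box $R=[P_0,P_1]\times[Q_0,Q_1]$ and cocycles $h\in\HH(\LL)$, $k\in\HH(\MM)$, write $h(R)=h(P_0,P_1)$ and $k(R)=k(Q_0,Q_1)$.

\begin{defn*}
The \emph{intersection pairing} is the bilinear form
\[
I(h,k):=\sum_{R\bmod\Gamma}h(R)\,k(R).
\]
\end{defn*}

\noindent
On transverse measures this is the geometric intersection number. What matters below is that $I$ does not depend on the hyperbolic structure.

\subsection{Centers}
\begin{lemma}\label{lem:Center}
For each plaque $Q$ of $\MM$ there is a plaque $O_Q$ of $\LL$ such that the three vertices of $Q$ lie beyond the three different sides of $O_Q$.
\end{lemma}

\begin{proof}
Let $\eta_1,\eta_2,\eta_3$ be the vertices of $Q$. None of them is an endpoint of a leaf of $\LL$. Let $F_i$ be the set of leaves of $\LL$ separating $\eta_i$ from the other two vertices.

A side of $Q$ ending at $\eta_i$ crosses $\LL$ arbitrarily far out. The angles are bounded below, so a leaf crossing it far enough out also crosses the other side ending at $\eta_i$. Such a leaf belongs to $F_i$. Thus the leaves crossing the side from $\eta_i$ to $\eta_j$ form the two disjoint, nonempty, closed sets $F_i$ and $F_j$, with $F_i$ preceding $F_j$. In particular $F_i$ has a member $g_i$ farthest from $\eta_i$.

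The leaves $g_1,g_2,g_3$ are distinct. A leaf separating $g_i$ from $g_j$ would belong to $F_i$ or $F_j$, contrary to the choice of $g_i$ and $g_j$. So $g_1,g_2,g_3$ are the sides of one plaque.
\end{proof}

We call $O_Q$ the \emph{center} of $Q$. Let $\eta$ be a vertex of $Q$, and let $P$ be a plaque separating $O_Q$ from $\eta$. Exactly two sides of $P$ separate $O_Q$ from $\eta$. Let $\xi_P$ be the vertex vector of $P$ at their common endpoint. With normals pointing toward $\eta$, the outward normals of these sides are $-s_P^-$ and $s_P^+$, so
\begin{equation}\label{eq:Xi}
\xi_P=s_P^+-s_P^-.
\end{equation}

\subsection{The sum of squares}\label{sec:Squares}
The aim of \S\ref{sec:Squares} is the following formula.

\begin{thm}\label{thm:Squares}
Let $X\in\Teich$ and $v\in T_X\Teich$. Put $h=d\sigma_\LL(v)$ and $k=d\sigma_\MM(v)$. Then
\[
I(h,k)=\frac12\sum_{Q\bmod\Gamma}\ \sum_{\eta}\ \sum_{P}\ h(O_Q,P)^2\;\xi_P\cdot\eta .
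\]
Here $\eta$ runs over the three vertex vectors of $Q$, and $P$ over the plaques of $\LL$ separating $O_Q$ from $\eta$.
\end{thm}

Choose one cocycle $u$ representing $v$. Let $a(P)$ and $b(Q)$ be the positions which Proposition~\ref{prop:Position} attaches to $\LL$ and $\MM$, for this same $u$. Let $W$ be the moment for $\LL$. For a box $R=[P_0,P_1]\times[Q_0,Q_1]$, write $W(R)=W(P_0,P_1)$.

For a box $R$ and a plaque $Q$, put
\[
\tau(R,Q):=\sum_\beta\big(W(R)-h(R)\,b(Q)\big)\cdot\nu_\beta .
\]
The sum is over the sides $\beta$ of $Q$ which meet $R$, that is, which belong to $[Q_0,Q_1]$. The vector $\nu_\beta$ is the outward normal of $Q$ along $\beta$.

\subsubsection{From boxes to triangles}
\begin{lemma}\label{lem:Regroup}
We have
\[
I(h,k)=\sum_{Q\bmod\Gamma}\ \sum_R\tau(R,Q),
\]
where $R$ runs over all boxes. The series converges absolutely.
\end{lemma}

\begin{proof}
Fix $R$, and put $f(Q)=h(R)\,b(Q)-W(R)$. Lemma~\ref{lem:Recover}, applied to $\MM$, gives
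\[
h(R)\,k(R)=\int_{Q_0}^{Q_1}s\cdot df .
\]
The outward normal of $Q$ is $-s_Q^-$ on the side of entry, and $s_Q^+$ on the side of exit. So the term of \eqref{eq:Integral} belonging to $Q$ is exactly $\tau(R,Q)$, including for $Q=Q_0$ and $Q=Q_1$. Hence $h(R)k(R)=\sum_Q\tau(R,Q)$, with absolute convergence.

By \eqref{eq:Equivariant} and Lemma~\ref{lem:Moment}, the terms in $u(\gamma)$ cancel from $W(\gamma R)-h(R)\,b(\gamma Q)$. Thus $\tau(\gamma R,\gamma Q)=\tau(R,Q)$. It follows that $I(h,k)$ is the sum of $\tau$ over the $\Gamma$-orbits of pairs $(R,Q)$. Since $\Gamma$ acts freely on plaques as well as on boxes, we may represent these orbits by letting $Q$ run modulo $\Gamma$ and $R$ over all boxes.
\end{proof}

\subsubsection{Far out toward a vertex}
Fix a plaque $Q$, with center $O$. The boxes meeting a side $\beta$ of $Q$ divide the leaves of $\LL$ which cross $\beta$ into consecutive intervals $[P_0,P_1]$. This division is locally finite along $\beta$, and consecutive intervals share an end plaque.

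Let $\eta$ be the vertex vector of $Q$ at one end of $\beta$. For a box $R$ meeting $\beta$, let $P_R$ be whichever of its end plaques $P_0,P_1$ is nearer to $\eta$.

\begin{lemma}\label{lem:Spike}
Let $R$ tend to $\eta$ along $\beta$. Then $R$ eventually meets both sides of $Q$ ending at $\eta$, and
\[
\big(W(O,P_R)-h(O,P_R)\,b(Q)\big)\cdot\eta\ \longrightarrow\ \frac12\sum_P h(O,P)^2\,\xi_P\cdot\eta,
\]
where $P$ runs over the plaques separating $O$ from $\eta$.
\end{lemma}

\begin{proof}
Let $x$ be a point of $R\cap\beta$, at distance $t$ from a fixed point of $\beta$. Near $x$, the distance between the two sides ending at $\eta$ is comparable to $e^{-t}$. The crossing angles are bounded below. So, for large $t$, the leaf of $\LL$ through $x$ crosses the other side within distance $\delta$ of $x$. Both crossing points then lie in $R$, which proves the first assertion.

Put $H=h(O,\cdot)$. By the definition of $W$ and by \eqref{eq:Xi}, the expression in the statement equals
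\begin{multline}\label{eq:Spike}
H(P_R)\,\big(a(P_R)-b(Q)\big)\cdot\eta\ -\ \tfrac12H(P_R)^2\,s^-_{P_R}\cdot\eta\\
+\ \tfrac12\sum_{P}H(P)^2\,\xi_P\cdot\eta,
\end{multline}
with the sum over the plaques between $O$ and $P_R$. We must show that the first two terms tend to zero. This follows from four estimates.
\begin{itemize}
\item By \eqref{eq:Decay}, $|\eta|_x=O(e^{-t})$.
\item Along $\beta$ there are $O(t)$ boxes between $O$ and $P_R$, and $h$ takes only finitely many values on boxes. So $H(P_R)=O(t)$.
\item The leaf with normal $s^-_{P_R}$ passes through $R$, so $|s^-_{P_R}|_x=O(1)$.
\item We have $|a(P_R)-b(Q)|_x=O(t)$.
\end{itemize}
To prove the last, write $R=[P_0,P_1]\times[Q_0,Q_1]$. The vector $a(P_R)-b(Q_0)$ transforms linearly under $\Gamma$, and there are finitely many orbits of boxes. So its norm at $x$ is bounded. Next choose, $\Gamma$-equivariantly in $R$, a geodesic segment $\kappa$ from $Q_0$ to $Q_1$. It stays within bounded distance of $x$, and it crosses both sides of $Q$ ending at $\eta$. Hence $\kappa\cap Q$ has length at least a constant times $e^{-t}$. Applying \eqref{eq:LogGrowth} to $\MM$ gives $|b(Q)-b(Q_0)|_x=O(t)$. The constant is uniform, again because there are finitely many orbits of boxes.

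The first two terms of \eqref{eq:Spike} are therefore $O(t^2e^{-t})$. The terms of the remaining sum all have one sign, and those beyond distance $t$ contribute little: since $\sum_R\tau(R,Q)$ converges absolutely, and each box far out contributes $\big(W(R)-h(R)\,b(Q)\big)\cdot\eta$ to it, the expression in the statement has a finite limit. So the sum converges to this same limit.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem~\ref{thm:Squares}]
Fix $Q$, with center $O$ and vertex vectors $\eta_1,\eta_2,\eta_3$. Let $\beta_{ij}$ be the side joining $\eta_i$ to $\eta_j$, with outward normal $\nu_{ij}$. For each $i$, choose a box far out toward $\eta_i$ which meets both sides ending there. Let $P^i$ be its end plaque nearer to $\eta_i$.

On $\beta_{ij}$, the interval $[P^i,P^j]$ is the union of the intervals of finitely many boxes. Let $\mathcal R$ be the set of all boxes arising in this way on the three sides. Suppose that a member of $\mathcal R$ meets two sides, with common vertex $\eta_i$. Its leaves from $\LL$ separate $\eta_i$ from the other two vertices, so they lie in $[O,P^i]$. This box therefore arises on both of these sides.

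The additivity of $h$ and $W$ now gives
\[
\sum_{R\in\mathcal R}\tau(R,Q)=\sum_{i<j}\big(W(P^i,P^j)-h(P^i,P^j)\,b(Q)\big)\cdot\nu_{ij}.
\]
The center $O$ is between $P^i$ and $P^j$. Subdivide there, use the symmetry of $h$ and $W$, and recall that the outward normals of the two sides at $\eta_i$ add up to $\eta_i$. We obtain
\[
\sum_{R\in\mathcal R}\tau(R,Q)=\sum_{i=1}^3\big(W(O,P^i)-h(O,P^i)\,b(Q)\big)\cdot\eta_i .
\]
As each $P^i$ tends to $\eta_i$, the sets $\mathcal R$ exhaust the boxes which meet a side of $Q$. Lemma~\ref{lem:Spike} gives the limit of the right side, and Lemma~\ref{lem:Regroup} finishes the proof.
\end{proof}

\subsection{Definiteness}
\begin{cor}\label{cor:Negative}
For every $X\in\Teich$ and every nonzero $v\in T_X\Teich$,
\[
I\big(d\sigma_\LL(v),\,d\sigma_\MM(v)\big)<0 .
\]
\end{cor}

\begin{proof}
The vectors $\xi_P$ and $\eta$ represent endpoints of leaves of $\LL$ and $\MM$ respectively, so they are not proportional. By \eqref{eq:Null}, every coefficient $\xi_P\cdot\eta$ in Theorem~\ref{thm:Squares} is strictly negative.

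Suppose that $I(h,k)=0$. Then $h(O_Q,P)=0$ whenever $P$ separates $O_Q$ from a vertex of $Q$. By additivity, $h$ vanishes on every pair of plaques crossed by one side of $Q$.

Every leaf $\alpha$ of $\LL$ enters some plaque $Q$. It cannot end at a vertex of $Q$, so it crosses a side of $Q$. Hence $\alpha$ lies in an interval $[P_0,P_1]$ on all of whose subintervals $h$ vanishes. These intervals are open in the space of leaves. Any interval is compact, and so can be subdivided into finitely many pieces, each lying in one of them. Thus $h=0$, and so $v=0$.
\end{proof}

\section{Earthquakes in shear coordinates}\label{sec:Earthquakes}

Let $\lambda,\mu\in\ML$ fill. Choose ideal triangulations $\LL$ and $\MM$ containing their respective supports. These are transverse. Otherwise their common leaves would form a nonempty lamination, which would support some nonzero $\nu\in\ML$ with $i(\lambda,\nu)=i(\mu,\nu)=0$.

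In this section we use $\sigma_\MM$ to identify $\Teich$ with an open convex cone $\mathcal C\subset\HH(\MM)$. We regard $\omega$ as a bilinear form on $\HH(\MM)$. In these coordinates $E_\mu$ is a translation, and we study $E_\lambda$.

\subsection{Less than a half turn}
Fix $x\in\mathcal C$. Put $x_t=E_{t\lambda}(x)$, and let $\Phi_t$ be the derivative of $E_{t\lambda}$ at $x$. It is a linear map of $\HH(\MM)$ preserving $\omega$.

\begin{lemma}\label{lem:HalfTurn}
For every $t$, the map $1+\Phi_t$ is invertible.
\end{lemma}

\begin{proof}
Suppose that $\Phi_tk=-k$ with $k\neq0$. Let $h\in\HH(\LL)$ describe, in $\LL$-coordinates, the tangent vector $k$ at $x$. In those coordinates $E_{t\lambda}$ is a translation. So the same $h$ describes the tangent vector $\Phi_tk=-k$ at $x_t$. Corollary~\ref{cor:Negative} gives $I(h,k)<0$ at $x$, and $I(h,-k)<0$ at $x_t$. This is a contradiction.
\end{proof}

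Let $\Hess_x$ denote the Hessian of $\ell_\lambda$ at $x$, in the linear coordinates of $\mathcal C$. It is positive semidefinite by Theorem~\ref{thm:Shear}(4).

\begin{prop}\label{prop:Turn}
For every $k\in\HH(\MM)$ we have $\omega(k,\Phi_1k)\ge0$. Equality implies that $\Hess_x(k,k)=0$.
\end{prop}

\begin{proof}
Let $Z_t$ be the derivative of the vector field $e_\lambda$ at $x_t$, so that $\dot\Phi_t=Z_t\Phi_t$. Since $\omega$ has constant coefficients, differentiating Theorem~\ref{thm:Kerckhoff}(2) gives
\begin{equation}\label{eq:Hessian}
\omega(p,Z_tq)=\Hess_{x_t}(p,q)\qquad\text{for all }p,q.
\end{equation}
Put $w=k+\Phi_1k$. Using Lemma~\ref{lem:HalfTurn}, define
\[
p_t=(1+\Phi_t)^{-1}w,\qquad q_t=\Phi_tp_t=w-p_t .
\]
Then $p_0=q_0=w/2$ and $p_1=k$. The function
\[
\varphi(t)=\omega(p_t,q_t)=\omega(p_t,w)
\]
therefore satisfies $\varphi(0)=0$ and $\varphi(1)=\omega(k,\Phi_1k)$. Differentiating the identity $(1+\Phi_t)p_t=w$ gives
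\begin{equation}\label{eq:Velocity}
(1+\Phi_t)\,\dot p_t=-Z_tq_t .
\end{equation}
As $\Phi_t$ preserves $\omega$, we have $\omega(\dot p_t,p_t)=\omega(\Phi_t\dot p_t,q_t)$. Hence
\begin{align*}
\dot\varphi(t)&=\omega(\dot p_t,p_t)+\omega(\dot p_t,q_t)
=\omega\big((1+\Phi_t)\dot p_t,\,q_t\big)\\
&=\omega(q_t,Z_tq_t)=\Hess_{x_t}(q_t,q_t)\ \ge\ 0 .
\end{align*}
This proves the inequality.

If $\varphi(1)=0$, then $\Hess_{x_t}(q_t,q_t)=0$ for all $t\in[0,1]$. The Hessian is semidefinite, so $q_t$ lies in its kernel, and $Z_tq_t=0$ by \eqref{eq:Hessian}. By \eqref{eq:Velocity}, $p_t$ is constant. Thus $k=p_0=q_0$, and $\Hess_x(k,k)=0$.
\end{proof}

\subsection{Monotonicity}
\begin{thm}\label{thm:Monotone}
For all distinct $x,y\in\mathcal C$,
\[
\omega\big(x-y,\ E_\lambda(x)-E_\lambda(y)\big)>0 .
\]
\end{thm}

\begin{proof}
Put $k=x-y$. Since $\mathcal C$ is convex, the left side equals
\[
\int_0^1\omega\big(k,\ d_{y+sk}E_\lambda\,(k)\big)\,ds .
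\]
By Proposition~\ref{prop:Turn}, the integrand is nonnegative.

Suppose that the integral vanishes. Then $\Hess_{y+sk}(k,k)=0$ for $0\le s\le1$, so $\ell_\lambda$ is affine on the segment from $y$ to $x$. Being real analytic, it is affine on the whole open interval $J$ in which the line through $x$ and $y$ meets $\mathcal C$. The function $\ell_\mu$ is affine on all of $\mathcal C$, because $e_\mu$ is the constant vector field $\mu$ and so $d\ell_\mu=\omega(\cdot,\mu)$.

Thus $\ell_\lambda+\ell_\mu$ is affine on $J$. But it is positive and proper on $\mathcal C$, so it tends to $+\infty$ at both ends of $J$. No affine function does this.
\end{proof}

\section{Anti-de Sitter spacetimes}\label{sec:AdS}

It remains to deduce the uniqueness of fixed points, and to translate it into the language of spacetimes.

\subsection{Fixed points}
\begin{thm}\label{thm:FixedPoint}
If $\lambda$ and $\mu$ fill $\Sigma$, then $E_\mu\circ E_\lambda$ has exactly one fixed point in $\Teich$.
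\end{thm}

\begin{proof}
Existence is the theorem of Bonsante and Schlenker~\cite{BS}. For uniqueness, use the coordinates of \S\ref{sec:Earthquakes}, in which $E_\mu$ is the translation by $\mu$. If $x$ and $y$ are both fixed, then
\[
E_\lambda(x)=x-\mu,\qquad E_\lambda(y)=y-\mu .
\]
Hence
\[
\omega\big(x-y,\ E_\lambda(x)-E_\lambda(y)\big)=\omega(x-y,\,x-y)=0 .
\]
Theorem~\ref{thm:Monotone} gives $x=y$.
\end{proof}

\subsection{Bending laminations}
We take spacetimes to be oriented, time-oriented and marked by $\Sigma$, and we identify two of them if there is an isometry preserving these data.

Mess~\cite{Mess} proved that the left and right holonomies $(X_l,X_r)$ give a bijection from the set of spacetimes to $\Teich\times\Teich$. The Fuchsian spacetimes correspond to the diagonal. He also proved that, with a suitable convention for left and right, the bending laminations satisfy
\begin{equation}\label{eq:Mess}
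X_l=E_{2\lambda_+}(X_r),\qquad X_r=E_{2\lambda_-}(X_l).
\end{equation}
By the earthquake theorem, these equations characterize $\lambda_\pm$. When $X_l\ne X_r$, the laminations $\lambda_+$ and $\lambda_-$ fill $\Sigma$; see \cite{BS}.

\begin{thm}\label{thm:Bending}
A non-Fuchsian anti-de Sitter spacetime over $\Sigma$ is determined by its bending laminations $(\lambda_+,\lambda_-)$. The resulting map is a homeomorphism from the space of non-Fuchsian spacetimes onto the set of filling pairs in $\ML\times\ML$.
\end{thm}

\begin{proof}
Let $(\lambda_+,\lambda_-)$ be a filling pair. By \eqref{eq:Mess}, the spacetimes with these bending laminations correspond bijectively to the fixed points $X_r$ of $E_{2\lambda_-}\circ E_{2\lambda_+}$. Theorem~\ref{thm:FixedPoint} shows that there is exactly one. It is not Fuchsian, since $\lambda_\pm\neq0$. So the map is a bijection.

The map $(X,\lambda)\mapsto(X,E_\lambda X)$ is a homeomorphism from $\Teich\times\ML$ to $\Teich\times\Teich$; see \cite{K83}. Hence $\lambda_\pm$ depend continuously on $(X_l,X_r)$. Finally, $\Teich\times\Teich$ and $\ML\times\ML$ are topological manifolds of the same dimension. By invariance of domain, the map is a homeomorphism onto its image.
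\end{proof}

\end{document}
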